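\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, latexsym, mathrsfs, fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\al}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\renewcommand{\phi}{\varphi}
\renewcommand{\d}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^2}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Case}[1]{\noindent \underline{Case #1:}}
\newcommand{\Step}[1]{\noindent \underline{Step #1:}}

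\begin{document}
\title[Compressible Flows with a Sign-Changing Disturbance]{Blow-up of Compressible Flows with\\ a Sign-Changing Disturbance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compressible Euler equations in three space dimensions for smooth data that differ from a constant state on
a bounded set. No sign condition is imposed. If the edge of the disturbance moves outward at the speed of sound during
any time interval, then the solution breaks down in finite time. A radial solution of any size is global only when it is
at rest. Every nonconstant irrotational and isentropic solution blows up: in finite time if its data are small, and in
finite or infinite time otherwise.
\end{abstract}
\maketitle

\section{Introduction}
Consider the compressible Euler equations
\begin{equation}\label{eu}
\d_t\rho + \dv(\rho u)=0, \qquad \rho(\d_t u+u\cdot\nabla u)+\nabla p=0, \qquad \d_t S+u\cdot\nabla S=0
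\end{equation}
in $\R^3$, where $p=\rho^\ga e^S/\ga$ for some $\ga>1$. Throughout the paper, the initial data $(\rho_0,u_0,S_0)$ are
smooth, $\rho_0$ is positive, and
\begin{equation}\label{da}
(\rho_0,u_0,S_0)=(1,0,0) \quad\text{outside a bounded set.}
\end{equation}
In these units, the sound speed $c=\sqrt{\ga p/\rho}$ of the constant state is equal to $1$. There is a unique smooth
solution on a maximal interval $[0,T_*)$, and its first derivatives become unbounded if $T_*$ is finite \cite{Ma}. For
the model equation $\Box u=u_t^2$ in three dimensions, John \cite{Jo1} proved that all nonzero data of compact support
lead to blow-up. We ask whether sound waves behave in the same way.

First, consider data of arbitrary size. For isentropic flow in one space dimension, the answer is affirmative by the
work of Chen, Pan and Zhu \cite{CPZ}. In three dimensions, the basic result is due to Sideris \cite{Si}. He showed that
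$T_*<\infty$ if the gas is compressed and outgoing near the edge $|x|=R$ of the disturbance, in the sense that $S_0\geq
0$ there and
\begin{equation}\label{sid}
\int_{|x|>r} \frac{(|x|-r)^2}{|x|}\,(\rho_0-1)\:dx>0, \qquad \int_{|x|>r} \frac{|x|^2-r^2}{|x|^3}\,\rho_0u_0\cdot x\:dx\geq 0
\end{equation}
for all $r<R$ close to $R$. He also treated data with a large outward momentum. Later results describe shocks
\cite{BSV, LS} and implosions \cite{MRRS} for special classes of data. Even in the radial case, the criteria we know
for large data require a sign or a sufficiently strong compression \cite{CYZ}.

Next, consider small data. Precise lifespans are known in the radial case \cite{Go, Yi}, and shock formation without
symmetry was established by Christodoulou \cite{Ch} and Christodoulou and Miao \cite{CM}; see also \cite{Sp}. In these
works, the compression has to dominate an error term, or else the profile of the data is fixed and the amplitude is
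taken below a threshold that depends on the profile. This leaves room for exceptional global solutions that are
arbitrarily small. Smallness by itself does not force a singularity, since Abbrescia, Speck and Yu \cite{ASY} have
recently obtained small solutions which are smooth on the entire spacetime.

To state our results, we introduce the radius of the disturbance
\begin{equation*}
R(t)=\sup\{|x| \::\: (\rho,u,S)(t,x)\neq(1,0,0)\}.
\end{equation*}
By finite speed of propagation, it grows at most at unit speed. Our first theorem says that this speed cannot be attained
on any interval by a global solution.

\begin{theorem}\label{t1}
Assume \eqref{da}. If there exist times $0\leq t_0<t_1<T_*$ such that
\begin{equation}\label{son}
R(t_1)-R(t_0)=t_1-t_0,
\end{equation}
then $T_*<\infty$.
\end{theorem}

Here, the size, the vorticity and the entropy of the data are unrestricted. The following condition on the data ensures
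\eqref{son} and does not involve a sign.

\begin{corollary}\label{c1}
Assume \eqref{da}, let $R=R(0)>0$, and suppose that $S_0=0$ near the sphere $|x|=R$. For small $\ell>0$, set
\begin{align*}
\mathcal M(\ell)&=\max_{|\om|=1} \left| \int_{x\cdot\om>R-\ell} (\rho_0-1+\rho_0u_0\cdot\om)\:dx \right|, \\
\mathcal E(\ell)&=\int_{|x|>R-\ell-\ell^2} \Bigl( |\rho_0-1|^2+|u_0|^2+|\nabla\rho_0|^2+|\nabla u_0|^2 \Bigr)\:dx.
\end{align*}
If $\mathcal M(\ell)/\mathcal E(\ell)$ is unbounded as $\ell\to0$, then $T_*<\infty$.
\end{corollary}

\begin{ex}
Suppose that $u_0=0$, $S_0=0$ and $\rho_0=1+f(x)e^{-1/(R-|x|)}$ just inside the sphere $|x|=R$, where $f$ is smooth and
does not vanish identically on that sphere. Then $\mathcal M(\ell)\geq e^{-5/(4\ell)}$ and $\mathcal E(\ell)\leq
e^{-3/(2\ell)}$ for small $\ell$. Thus, blow-up occurs for any choice of the data further inside. One may take $f<0$,
which violates \eqref{sid}.
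\end{ex}

For radial data, we answer the question completely.

\begin{theorem}\label{t2}
Assume \eqref{da} and suppose that the data are radially symmetric. Then $T_*=\infty$ if and only if $u_0\equiv0$ and the
initial pressure is identically $1/\ga$, in which case the solution is stationary.
\end{theorem}

Our last result covers all irrotational and isentropic data.

\begin{theorem}\label{t3}
Assume \eqref{da}. Suppose that $S_0\equiv0$, $\curl u_0\equiv0$ and $(\rho_0,u_0)\not\equiv(1,0)$.
\begin{itemize}
\item[(a)] There is a constant $\e_1>0$, depending only on $\ga$, such that $T_*<\infty$ whenever $R(0)\leq1$ and
$\|(\rho_0-1,u_0)\|_{H^{12}}\leq\e_1$.
\item[(b)] For data of any size, either $T_*<\infty$, or else
\begin{equation*}
\liminf_{t\to\infty}\: t^{26-m}\, \|(\rho-1,u)(t)\|_{H^m}>0 \qquad\text{for each integer $m\geq26$.}
\end{equation*}
\end{itemize}
\end{theorem}

\begin{rem}
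We have not excluded the second alternative in part (b), so finite-time blow-up of \textit{all} large irrotational data
without symmetry remains unproved. By Theorem \ref{t1} and Lemma \ref{fr}, that alternative would require $R(t)-t$ to
decrease strictly to a finite limit, as it does when $R(t)=\sqrt{1+t^2}$. The obstacle is that unique continuation
across timelike surfaces can fail for wave operators with smooth coefficients \cite{AB}.
\end{rem}

Our argument bears some resemblance to the method by which Karageorgis \cite{Ka} proved blow-up for slowly decaying semilinear waves with
a potential. He works in an exterior region that the interior cannot influence, compares the solution with an auxiliary
one in that region, and concludes with a convexity inequality in the style of Glassey \cite{Gl}. No hypothesis on the
interior is then needed. In our case, the exterior region is a layer behind the front and the auxiliary solution comes
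from Burgers' equation, as in the work of John \cite{Jo2} and H\"ormander \cite{Ho1}. If the layer contains a
compression, we reach a contradiction using a sharp, localized form of the convexity inequality of Sideris. If it
contains only a rarefaction, then no shock forms inside the layer. However, the rarefaction spreads until it carries more
energy than the whole solution has. Thus, the layer cannot radiate at all. This is ruled out by unique continuation from
infinity, in the spirit of \cite{ASS, IK}.

Section \ref{pre} collects some standard facts about \eqref{eu}, and section \ref{rad} studies the function $R(t)$.
Section \ref{ape} contains the main estimate for global solutions, which is applied to the layer behind the front in
section \ref{lay}. We prove Theorem \ref{t1} and its corollary in section \ref{BF}, and the other two theorems in section
\ref{BD}. The two uniqueness results that we need are stated in section \ref{app}.

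\section{Preliminaries}\label{pre}
We write $r=|x|$, $\om=x/r$, $u_r=u\cdot\om$, and we set
\begin{equation*}
\b=\frac{\ga-1}{2}\:, \qquad \ka=\frac{\ga+1}{2}\:.
\end{equation*}
The data are assumed to be nonconstant. Since \eqref{eu} is reversible, uniqueness and finite speed of propagation
\cite{Ma, Si} give
\begin{equation}\label{lip}
R(t)>0, \qquad |R(t)-R(t')|\leq|t-t'|.
\end{equation}

The function $\tilde\rho=\rho e^{S/\ga}$ satisfies the same continuity equation as $\rho$, and $p=\tilde\rho^\ga/\ga$.
It follows that the energy
\begin{equation}\label{en}
E=\int_{\R^3} \left( \frac{\rho|u|^2}{2}+\Pi(\tilde\rho) \right) dx, \qquad
\Pi(\tilde\rho)=\frac{p-1/\ga-(\tilde\rho-1)}{\ga-1}
\end{equation}
is conserved. The function $\Pi$ is strictly convex with $\Pi(1)=\Pi'(1)=0$ and $\Pi''(1)=1$, and
\begin{equation}\label{Pi}
|\tilde\rho-1|+|p-1/\ga|\leq C\bigl(\Pi^{1/2}+\Pi\bigr).
\end{equation}

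Let $K(t)$ be the union of the supports of $S(t,\cdot)$ and $\curl u(t,\cdot)$. Where $S$ vanishes, $\rho^{-1}\curl u$
obeys a linear homogeneous equation along the particle paths. Hence, the compact set $K(t)$ moves with the fluid. We
denote by $R_K(t)$ the maximum of $|x|$ on $K(t)$, with $R_K=0$ if this set is empty. Then $R_K$ is locally Lipschitz and
$R_K\leq R$.

In an isentropic region, put $\sigma=(c-1)/\b$ and $U=(\sigma,u)$. The equations become
\begin{equation*}
\d_t\sigma+u\cdot\nabla\sigma+(1+\b\sigma)\dv u=0, \qquad \d_tu+u\cdot\nabla u+(1+\b\sigma)\nabla\sigma=0.
\end{equation*}
This is a symmetric hyperbolic system, which we abbreviate as
\begin{equation}\label{sy}
\mathscr LU+Q(U,\nabla U)=0
\end{equation}
with $\mathscr L$ linear and $Q$ bilinear.

Consider a family of exterior domains $D(t)=\{r\geq Y(t,\om)\}$, where $Y>0$ is smooth, and let $\nu$ be the unit normal
that points into $D(t)$. We call the family \textit{spacelike} if the normal velocity of its boundary exceeds
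$u\cdot\nu+c$ at each boundary point.

\begin{lemma}\label{ei}
No particle enters a spacelike family $D(t)$. If the flow is isentropic in $D(t)$, and if $V$ is a smooth solution of
$\mathscr LV+Q(U,\nabla V)=f$ that vanishes for large $r$, then
\begin{equation*}
\frac{d}{dt}\,\|V\|_{L^2(D(t))}\leq C\sup_{D(t)}|\nabla U|\cdot\|V\|_{L^2(D(t))}+\|f\|_{L^2(D(t))}.
\end{equation*}
\end{lemma}

\begin{proof}
Particles have normal velocity $u\cdot\nu$, which gives the first assertion. For the second, multiply by $V$ and
integrate by parts. The boundary term has the favorable sign because $u\cdot\nu+c$ is the largest characteristic speed in
the direction $\nu$.
\end{proof}

Let $\Omega$ denote the three infinitesimal rotations, acting on $u$ as Lie derivatives. We write
$\Gamma^\al=\d_x^{\al'}\Omega^{\al''}$ for a product of translations and rotations, and set $|\al|=|\al'|+|\al''|$. These
operators commute with $\mathscr L$ and act on $Q(U,\nabla V)$ by the Leibniz rule. Given an exterior domain $D$, define
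\begin{equation*}
\|U\|_{k,D}=\sum_{|\al|\leq k}\|\Gamma^\al U\|_{L^2(D)}, \qquad |U|_{k,D}=\sum_{|\al|\leq k}\:\sup_D\: r\,|\Gamma^\al U|.
\end{equation*}
For $r\geq1$, pointwise bounds on the $\Gamma$-derivatives are equivalent to bounds on the derivatives with respect to
$(r,\om)$. Thus, the Sobolev and interpolation inequalities on a half-line times $\Sp$ give
\begin{equation}\label{so}
|U|_{k,D}\leq C\|U\|_{k+2,D}, \qquad |U|_{j,D}\leq C\,|U|_{0,D}^{1-j/k}\,|U|_{k,D}^{j/k} \quad (0<j<k)
\end{equation}
whenever $D=\{r\geq r_0\}$ with $r_0\geq1$. The constants do not depend on $r_0$.

Finally, in the region $r>R_K(t)$, one has $u=\nabla\phi$ with $\phi=-\int_r^\infty u_r\,dr$. Bernoulli's law
\begin{equation}\label{be}
\phi_t+|\nabla\phi|^2/2+\sigma+\b\sigma^2/2=0
\end{equation}
holds there, and eliminating $\sigma$ leads to
\begin{equation}\label{po}
\phi_{tt}-c^2\Delta\phi+2\nabla\phi\cdot\nabla\phi_t+\nabla^2\phi\,(\nabla\phi,\nabla\phi)=0, \qquad
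c^2=1-(\ga-1)\bigl(\phi_t+|\nabla\phi|^2/2\bigr).
\end{equation}
For the function $\Psi=r\phi$, this can be written as
\begin{equation}\label{Ps}
(\d_t^2-\d_r^2)\Psi=r^{-2}\Delta_\om\Psi+r\,\mathcal N(U,\nabla U),
\end{equation}
where $\mathcal N$ is a polynomial with no constant or linear terms. Suppose that $D=\{r\geq t+a\}$ is disjoint from
$K(t)$, where $|a|\leq L$, $R(0)\leq L$, $L\geq1$ and $t\geq2L$. The integral that defines $\phi$ is then over an interval
of length at most $2L$. If $|U|_{k,D}\leq1$, we deduce that all derivatives of $\Psi$ with respect to $(t,r,\om)$ up to
order $k$ are bounded in $D$ by $C(k,\ga,L)\,|U|_{k,D}$.

\section{The Radius of the Disturbance}\label{rad}
In this section, we show that the front of a global solution either never advances or else stays close to a sound cone.

\begin{lemma}\label{cv}
The function $R(t)^2-t^2$ is convex on any open interval on which $R>R_K$.
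\end{lemma}

\begin{proof}
Convexity is a local property. If the lemma fails, we may thus find $t_1<t_2$ in the interval with
$t_2-t_1<R(t_1)+R(t_2)$, and a polynomial $f_0(t)=(t-t_c)^2+k_0$, such that $R^2=f_0$ at $t_1,t_2$ and $R^2>f_0$ somewhere
in between. We must have $k_0\geq0$. Otherwise, $t_1$ and $t_2$ would lie on the same branch of $\sqrt{f_0}$, whose slope
exceeds $1$ in absolute value, contrary to \eqref{lip}.

Given a small $\eta>0$, choose the constant $k_1$ so that
\begin{equation*}
f(t)=f_0(t)+\eta(t-t_1)(t_2-t)+k_1
\end{equation*}
touches $R^2$ from above on $[t_1,t_2]$. Then $k_1$ stays bounded away from zero as $\eta\to0$, and contact occurs at an
interior time $t_*$. Pick a point $x_*$ in the support of the disturbance at that time with $|x_*|=R(t_*)$.

Near $(t_*,x_*)$, we regard \eqref{po} as a linear equation for $\phi$ with smooth coefficients. The solution vanishes
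where $h=|x|^2-f(t)$ is positive, so the coefficients agree with those of the wave operator to infinite order at
$(t_*,x_*)$. At that point,
\begin{equation*}
|\nabla h|^2-h_t^2=4f-(f')^2=4k_0+4k_1+O(\eta)>0,
\end{equation*}
while the second derivative of $h$ along any null line parametrized by $t$ is $2\eta>0$. By Lemma \ref{uc}, $\phi$
vanishes near $(t_*,x_*)$. In view of \eqref{be}, this contradicts the choice of $x_*$.
\end{proof}

If $R(t)=R_K(t)$, then an outermost particle of $K(t)$ lies on the edge of the disturbance and so has zero velocity at
time $t$. This gives
\begin{equation}\label{RK}
R_K(t+h)\geq R_K(t)-o(|h|) \quad\text{as $h\to0$.}
\end{equation}
In particular, $R'=R_K'=0$ almost everywhere on the set where $R=R_K$.

\begin{lemma}\label{fr}
Suppose that $T_*=\infty$ and that $R$ is differentiable at some $t_0>0$ with $R(t_0)>R_K(t_0)$. Assume either that
$R'(t_0)>0$ or that $K$ is empty. Then $R>R_K$ on $[t_0,\infty)$, and there is a real number $q_\infty$ such that
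\begin{equation}\label{qi}
0\leq R(t)-t-q_\infty\leq C/t \qquad\text{for all large $t$.}
\end{equation}
If $R'(t_0)=1$, then $R(t)=t+q_\infty$ for all $t\geq t_0$. If $K$ is empty, then $|q_\infty|\leq R(0)$.
\end{lemma}

\begin{proof}
Suppose that $R'(t_0)>0$ and that $t_1>t_0$ is the first time at which $R=R_K$. By Lemma \ref{cv}, $RR'-t$ is
nondecreasing on $(t_0,t_1)$, so $R'$ has a positive lower bound there. Together with \eqref{RK}, this gives $R<R_K$ just
before $t_1$, which is absurd. Thus, $R>R_K$ on $[t_0,\infty)$, and this is also true when $K$ is empty.

By convexity, we now have
\begin{equation*}
R(t)^2\geq R(t_0)^2+2R(t_0)R'(t_0)(t-t_0)+(t-t_0)^2, \qquad t\geq t_0.
\end{equation*}
The nonincreasing function $R(t)-t$ therefore has a finite limit $q_\infty$, and it is constant for $t\geq t_0$ if
$R'(t_0)=1$. When $K$ is empty, we may let $t_0\to0$ to get $R(t)\geq t-R(0)$. Finally, $R(t)^2-(t+q_\infty)^2$ is convex
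and $o(t)$ at infinity. It is thus nonincreasing, and \eqref{qi} follows.
\end{proof}

\section{A Priori Estimates}\label{ape}
In this section and the next, we assume that
\begin{equation}\label{L}
T_*=\infty, \qquad \max\bigl(1,\,R(0),\,E,\,\sup|S_0|\bigr)\leq L.
\end{equation}
Unless stated otherwise, constants depend only on $\ga$ and $L$. We shall prove that a global solution which is regular
behind its front must decay faster than a free wave.

\begin{theorem}\label{key}
There exist $\theta\in(0,1)$, $T_0\geq4L$ and $C>0$ with the following property. Let $T\geq T_0$, $|a|\leq L$ and
$D_t=\{r\geq t+a\}$. Suppose that $D_t$ is disjoint from $K(t)$ and that $|U(t)|_{10,D_t}\leq1$ for all $T/2\leq t\leq
T$. Then
\begin{equation*}
|U(T)|_{0,D_T}\leq CT^{-\theta}.
\end{equation*}
\end{theorem}

The hypotheses of this theorem are in force for the rest of the section. For $y\geq a$, define
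\begin{equation*}
F_0(y,\om)=-\Psi\bigl(T,(T+y)\om\bigr), \qquad A=-\d_yF_0.
\end{equation*}
These functions vanish for $y\geq L$, and their derivatives up to order $9$ are bounded. The right hand side of \eqref{Ps}
is $O(1/T)$, together with its $(r,\om)$-derivatives up to order $5$. An incoming ray, followed backward from $D_T$,
reaches the region $r\geq t+L$ within time $L$. Integrating along it, we find
\begin{equation}\label{in}
(\d_t+\d_r)\Psi=O(1/T) \quad\text{in $D_T$ at time $T$,}
\end{equation}
also with five derivatives. In particular, $rU=(A,A\om)+O(1/T)$ at that time.

Set $q=r-t$ and $\tau=\log(t/T)$. We solve Burgers' equation $v_\tau+\ka vv_q=0$ with initial value $A$ by the formulas
\begin{equation*}
X(\tau,y,\om)=y+\ka\tau A(y,\om), \qquad \mu=\d_yX=1+\ka\tau A_y, \qquad v(\tau,X,\om)=A(y,\om).
\end{equation*}
These define $v$ for $q\geq X(\tau,y_1,\om)$, provided that $\mu>0$ for all $y\geq y_1$. The primitive $F=\int_q^\infty
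v\,dq$ satisfies
\begin{equation}\label{F}
F_\tau=\frac{\ka v^2}{2}\:, \qquad F(\tau,X,\om)=F_0(y,\om)-\frac{(X-y)^2}{2\ka\tau}\:.
\end{equation}
In the next two lemmas, $\La\geq2$ is a parameter and $P$ stands for any expression of the form $C\La^C$. Both lemmas
assume that $T\geq P$ for a sufficiently large expression of this form.

\begin{lemma}[Stability]\label{st}
Let $a+1/\La\leq y_1\leq\La$ and $1/\La\leq\tau_1\leq\La$. Suppose that $\mu\geq1/\La$ whenever $y\geq y_1-1/\La$,
$\om\in\Sp$ and $0\leq\tau\leq\tau_1$. For each $0\leq\tau\leq\tau_1$, the region $q\geq X(\tau,y_1,\om)$ is then disjoint
from $K(t)$, and in this region
\begin{equation*}
|rU-(v,v\om)|\leq P/T.
\end{equation*}
\end{lemma}

\begin{proof}
We work in the slightly larger domains
\begin{equation*}
D(t)=\{q\geq X(\tau,y(\tau),\om)\}, \qquad y(\tau)=y_1-\frac{1-\tau/\tau_1}{\La}\:.
\end{equation*}
There, the derivatives of $v$ and $F$ up to order $8$ are $O(P)$. All functions below vanish for $q\geq L$, so we may
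assume that $|q|\leq P$. In particular, $r=t+O(P)$.

\Step{1} We construct an approximate solution. Let $\bar\phi=-F/r$ and $\bar u=\nabla\bar\phi$, and define the small
function $\bar\sigma$ by \eqref{be}. If we insert $\bar\phi$ in the left hand side of \eqref{po}, we obtain
\begin{equation*}
-2r^{-2}(v_\tau+\ka vv_q)+O(Pt^{-3})=O(Pt^{-3}),
\end{equation*}
and the same bound holds for five $\Gamma$-derivatives. Thus, $\bar U=(\bar\sigma,\bar u)$ solves \eqref{sy} up to an
error $f$ with $\|f\|_{5,D(t)}\leq Pt^{-2}$. Moreover,
\begin{equation}\label{Ub}
r\bar U=(v,v\om)+O(P/t), \qquad |\bar U|_{6,D(t)}\leq P, \qquad |\nabla\bar U|\leq Cg(\tau)/t+P/t^2,
\end{equation}
where $g(\tau)=\sup_{D(t)}|v_q|$. Let $s\geq0$ be the supremum of $-\ka A_y$ for $y\geq y_1-1/\La$. Since $v_q=A_y/\mu$
and $1-\tau_1s\geq1/\La$, we have
\begin{equation}\label{g}
\ka g(\tau)\leq\frac{C}{1+\tau}+\frac{s}{1-\tau s}\:, \qquad \int_0^{\tau_1}g(\tau)\:d\tau\leq C\log\La.
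\end{equation}
At time $T$, one has $\bar\phi=\phi$. In view of \eqref{in} and \eqref{be}, the difference $e=U-\bar U$ is then such that
$\|e(T)\|_{5,D(T)}\leq P/T$.

\Step{2} Suppose that $D(t)$ is disjoint from $K(t)$ and $\|e\|_{5,D(t)}\leq T^{-1/2}$ on some interval that starts at
$T$. After flattening the boundary, the Sobolev inequality gives $|e|_{3,D(t)}\leq P\|e\|_{5,D(t)}$. On the boundary, the
normal velocity and the largest characteristic speed are
\begin{equation*}
1+\frac{\ka v}{t}+\frac{\mu}{\La\tau_1t}+O(Pt^{-2}), \qquad 1+\frac{\ka v}{t}+O(PT^{-1/2}t^{-1}),
\end{equation*}
respectively. Since $\mu/(\La\tau_1)\geq\La^{-3}$, the family $D(t)$ is spacelike.

\Step{3} The difference satisfies $\mathscr Le+Q(U,\nabla e)=-Q(e,\nabla\bar U)-f$. Assign the weight
$w(\al)=|\al'|+2|\al''|$ to $\Gamma^\al$ and consider
\begin{equation*}
\mathcal H(t)=\sum_{|\al|\leq5}\la^{-w(\al)}\,\|\Gamma^\al e\|_{L^2(D(t))}, \qquad \la\geq1.
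\end{equation*}
Commuting the equation with $\Gamma^\al$ produces the following terms, where the factors of $\Gamma^\al$ are split between
$\Gamma^{\al_1}$ and $\Gamma^{\al_2}$:
\begin{equation*}
Q(\Gamma^{\al_2}e,\nabla\Gamma^{\al_1}\bar U), \qquad Q(\Gamma^{\al_1}\bar U,\nabla\Gamma^{\al_2}e), \qquad
Q(\Gamma^{\al_1}e,\nabla\Gamma^{\al_2}e).
\end{equation*}
In the last two, $\al_1\neq0$. In the first two, either the coefficient is a component of $\nabla\bar U$ and the
derivative of $e$ has weight $w(\al)$, or else the coefficient is $O(P/t)$ and the derivative of $e$ has smaller weight.
The third term has a factor of order at most $3$, so its norm is at most $Pt^{-1}\|e\|_{5,D(t)}^2$. Lemma \ref{ei} and
\eqref{Ub} now give
\begin{equation*}
\mathcal H'(t)\leq\Bigl( Cg(\tau)+P\la^{-1}+P\la^{10}T^{-1/2} \Bigr)\,\frac{\mathcal H(t)}{t}+\frac{P}{t^2}\:,
\end{equation*}
with $P$ independent of $\la$. Choose $\la=P\La$. For $T$ as large as we have assumed, the last two terms in parentheses
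add up to at most $2/\La$. Using \eqref{g} and Gronwall's inequality, we get $\|e\|_{5,D(t)}\leq P/T$ with a new $P$. This
improves the bound assumed in Step 2, while Lemma \ref{ei} keeps $K(t)$ away from $D(t)$. By continuity, both properties
persist until $\tau=\tau_1$, and the result follows from \eqref{Ub}.
\end{proof}

The next lemma is obtained by integrating over a region in which the solution may be very large. Only the conservation
laws and convexity are used in that region.

\begin{lemma}[Comparison Lemma]\label{cl}
Under the assumptions of Lemma \ref{st}, let $a\leq q_0\leq\La$ and $|b|\leq\La$. Let $\psi\geq0$ be a smooth function on
$\Sp$ with integral $1$ and $\|\psi\|_{\mathcal C^2}\leq\La$. If $q_0+b\tau_1\geq X(\tau_1,y_1,\om)$ on the support of
$\psi$, then
\begin{equation}\label{hl}
\int_{\Sp}\left( F(\tau_1,q_0+b\tau_1,\om)-F_0(q_0,\om)+\frac{b^2\tau_1}{2\ka} \right)\psi(\om)\:d\om\geq-\frac{P}{T}\:.
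\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth nondecreasing function that equals $0$ on $(-\infty,0]$ and $1$ on $[1/T,\infty)$, and let $G$ be
its primitive with $G(0)=0$. We evaluate both at $q-q_0-b\tau$ and set
\begin{equation*}
\xi=\frac bt\:, \qquad k=\frac{\ga-3}{\ga+1}\:, \qquad \Theta=\frac{\psi G}{r}\:, \qquad \zeta=(1+k\xi)\,\frac{\psi\chi}{r}\:.
\end{equation*}
Define $\rho_1=\rho$ outside $K(t)$ and $\rho_1=-\rho$ on $K(t)$. Since $K(t)$ moves with the fluid, $\rho_1$ is a weak
solution of the continuity equation. Thus, the functional
\begin{equation*}
I(t)=\int_{\R^3}\bigl( \zeta(\rho_1-1)+\rho u\cdot\nabla\Theta \bigr)\:dx
\end{equation*}
has derivative
\begin{equation*}
I'=\int_{\R^3}\Bigl( \zeta_t(\rho_1-1)+\rho_1u\cdot\nabla\zeta+\rho u\cdot\nabla\Theta_t+\rho\nabla^2\Theta\,(u,u)
+(p-1/\ga)\Delta\Theta \Bigr)\:dx.
\end{equation*}
The integrand is supported in a shell $|q|\leq P$. There, we have
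\begin{equation*}
\Theta_t=-(1+\xi)\frac{\psi\chi}{r}\:, \qquad \Delta\Theta=\frac{\psi\chi'}{r}+O(Pt^{-3}), \qquad
\nabla^2\Theta=\frac{\psi\chi'}{r}\,\om\otimes\om+O(Pt^{-2}).
\end{equation*}
The terms that contain $\chi'$ add up to $H\psi\chi'/r$, where
\begin{equation*}
H=-(1+k\xi)(1+\xi)(\rho_1-1)+\bigl((1+k\xi)\rho_1-(1+\xi)\rho\bigr)u_r+\rho u_r^2+p-1/\ga.
\end{equation*}
The other terms are bounded by
\begin{equation*}
Pt^{-3}\bigl( |\rho_1-1|+\rho|u|+|p-1/\ga| \bigr)+Pt^{-2}\bigl( \rho|u|^2+\rho|u|\,\mathbf 1_{K(t)} \bigr).
\end{equation*}
The shell has volume $O(Pt^2)$, the mass of $K(t)$ is bounded, and $\rho$ is comparable to $\tilde\rho$. By \eqref{en},
\eqref{Pi} and the Cauchy--Schwarz inequality, these terms contribute $O(Pt^{-2})$ to $I'$.

We claim that $H\geq-\xi^2/\ka-C|\xi|^3$ at every point.

\Case{1} Outside $K(t)$, we have $S=0$ and $\rho_1=\rho$. Minimizing over $u_r$, we get
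\begin{equation*}
H\geq(\ga-1)\Pi(\rho)-\bigl((1+k)\xi+O(\xi^2)\bigr)(\rho-1)-\frac{(1-k)^2\xi^2}{4}\:.
\end{equation*}
Since $\xi$ is small and $\Pi$ is strictly convex, minimizing over $\rho>0$ gives
\begin{equation*}
H\geq-\left( \frac{(1+k)^2}{2(\ga-1)}+\frac{(1-k)^2}{4} \right)\xi^2-C|\xi|^3=-\frac{\xi^2}{\ka}-C|\xi|^3.
\end{equation*}

\Case{2} On $K(t)$, we have $\rho_1=-\rho$ and
\begin{align*}
H&=\rho\,(u_r-1-k\xi)(u_r-1-\xi)+(1+k\xi)(1+\xi)+p-1/\ga\\
&\geq1-1/\ga+p-C\xi^2\rho-C|\xi|.
\end{align*}
This is positive because $\ga>1$, $\rho\leq C(1+p)$ and $\xi$ is small.

The claim is proved. Since $\psi\chi'/r$ has integral $t+O(P)$, we conclude that
\begin{equation*}
I(Te^{\tau_1})-I(T)\geq-\frac{b^2\tau_1}{\ka}-\frac PT\:.
\end{equation*}
At the initial time, we may evaluate $I$ using \eqref{in}, and at the final time, using Lemma \ref{st}. At both times,
$\rho_1-1$ and $\rho u_r$ are equal to $(v+O(P/T))/r$ on the support of $\Theta$. Thus,
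\begin{equation*}
I=2\int_{\Sp}F(\tau,q_0+b\tau,\om)\,\psi(\om)\:d\om+O(P/T), \qquad \tau=0,\tau_1,
\end{equation*}
which proves \eqref{hl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Put $\de=T^{-\theta}$. We shall apply the two lemmas with $\La=\de^{-M}$, where $M$ is large and independent of $\theta$.
Once $M$ is fixed, we choose $\theta$ so small and $T_0$ so large that all the expressions $P$ which occur are at most
$T^{1/2}\leq\de^{30}T$.

Let $s(y,\om)=-\ka A_y$ and let $s_0\geq0$ be the maximum of $s$ for $y\geq a+\de$.

\Step{1} We show that $s_0\leq\de^6/2$. Suppose not, set $\nu_0=s_0/(4L)$, and let $(y_*,\om_*)$ maximize
$s(y,\om)+\nu_0y$ over $[a+\de,L]\times\Sp$. The value $s_*=s(y_*,\om_*)$ is at least $s_0/2$, so $y_*<L$. It follows that
$\nu_1=-s_y(y_*,\om_*)\geq\nu_0$. Take $\tau_1=1/s_*$, which lies between a positive constant and $4\de^{-6}$. Then
\begin{equation}\label{m1}
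\mu(\tau,y,\om)\geq\min\bigl(1,\:\tau_1\nu_0(y-y_*)\bigr)
\end{equation}
for all $y\geq y_*$, $\om\in\Sp$ and $0\leq\tau\leq\tau_1$, while
\begin{equation}\label{m2}
\mu(\tau_1,y,\om_*)=\tau_1\Bigl( \nu_1(y-y_*)+O\bigl((y-y_*)^2\bigr) \Bigr).
\end{equation}
With $\eta=\de^7$, we now choose
\begin{equation*}
y_1=y_*+\eta/2, \quad y_+=y_*+\eta, \quad q_0=y_*-3\eta, \quad X_+=X(\tau_1,y_+,\om_*), \quad b=\frac{X_+-q_0}{\tau_1}\:.
\end{equation*}
By \eqref{m1}, the hypotheses of Lemma \ref{st} hold. Consider the function
\begin{equation*}
\Xi(y)=F_0(y,\om_*)-\frac{(X_+-y)^2}{2\ka\tau_1}\:, \qquad \Xi'(y)=\frac{X_+-X(\tau_1,y,\om_*)}{\ka\tau_1}\:.
\end{equation*}
According to \eqref{F} and \eqref{m2}, the value at $\om_*$ of the expression in parentheses in \eqref{hl} is
\begin{equation*}
\Xi(y_+)-\Xi(q_0)=\frac{1}{\ka\tau_1}\int_{q_0}^{y_+}(y-q_0)\,\mu(\tau_1,y,\om_*)\:dy
=-\frac{8\nu_1\eta^3}{3\ka}+O(\eta^4)\leq-\de^{28}.
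\end{equation*}
The $\om$-derivatives of $X$ and $F$ are bounded by a fixed power of $1/\de$, and $X_+-X(\tau_1,y_1,\om_*)$ is at least a
fixed power of $\de$ by \eqref{m1}. Hence, there is a spherical cap around $\om_*$, whose radius is a fixed power of
$\de$, on which $X_+\geq X(\tau_1,y_1,\om)$ and the expression in parentheses is at most $-\de^{28}/2$. Choosing $\psi$ to
be supported in this cap, we contradict Lemma \ref{cl}.

\Step{2} We show that $|A|\leq\de$ for $y\geq a+2\de$. Step 1 already gives
\begin{equation*}
A(y,\om)=\frac1\ka\int_y^\infty s\:dy\leq C\de^6\leq\de.
\end{equation*}
Suppose that $A(y_1,\om_1)<-\de$ for some $y_1\geq a+2\de$. Then $A(y_1,\om)\leq-\de/2$ on a cap of area at least
$\de^2/C$. Step 1 allows us to apply Lemma \ref{st} with $\tau_1=\de^{-6}$, since $\mu\geq1/2$ up to that time. For each
$\om$ in the cap, we have
\begin{equation*}
\int_{X(\tau_1,y_1,\om)}^\infty v^2\:dq=\int_{y_1}^\infty A^2\,(1+\ka\tau_1A_y)\:dy\geq\frac{\ka\tau_1}{3}\,|A(y_1,\om)|^3
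\geq\frac{\ka}{24\,\de^3}\:.
\end{equation*}
By Lemma \ref{st}, the kinetic energy at time $Te^{\tau_1}$ is then at least $1/(C\de)-1$. This contradicts the
conservation of energy when $T_0$ is large.

Since $A_y$ is bounded, we conclude that $|A|\leq C\de$ for all $y\geq a$. The theorem now follows from \eqref{in}.
\end{proof}

\section{The Layer behind the Front}\label{lay}
We continue to assume \eqref{L}. First, we use Theorem \ref{key} to show that a layer which is small at one time does not
radiate.

\begin{prop}\label{dec}
There exists $\e_0>0$ with the following property. Let $0<\ell\leq1$, $|a|+\ell\leq L$ and $T\geq4L$. Suppose that
$D=\{r\geq T+a\}$ is disjoint from $K(T)$ and that $\|U(T)\|_{12,D}\leq\e_0\ell^2$. Then the region $r\geq t+a+\ell$ is
disjoint from $K(t)$ for $t\geq T$. In this region, $\Psi$, $U$ and all their derivatives with respect to $(t,r,\om)$
decay faster than any power of $t$.
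\end{prop}

\begin{proof}
Set $\e=\e_0\ell^2$ and consider the domains
\begin{equation*}
D(t)=\{r\geq t+a(t)\}, \qquad a(t)=a+\ell-\ell\,(T/t)^{\theta/4}.
\end{equation*}
We omit $D(t)$ from the notation for the norms. As long as this family is spacelike, it is disjoint from $K(t)$, and Lemma
\ref{ei} applied to the derivatives of \eqref{sy} gives
\begin{equation}\label{hi}
\frac{d}{dt}\,\|U\|_m\leq C_m\,t^{-1}\,|U|_k\,\|U\|_m, \qquad k=\left\lfloor\frac{m+1}{2}\right\rfloor.
\end{equation}

\Step{1} Consider the maximal interval starting at $T$ on which $D(t)$ is spacelike and $\|U\|_{12}<2\e$. It is nonempty
when $\e_0$ is small. On this interval, $|U|_{10}\leq C\e\leq1$ by \eqref{so}. Since $a(t)$ is increasing, Theorem
\ref{key} gives $|U(t)|_0\leq Ct^{-\theta}$ whenever $t\geq\max(T_0,2T)$. Combining the two bounds, we get
\begin{equation*}
|U(t)|_0\leq C\e^{3/4}\,(T/t)^{\theta/4}
\end{equation*}
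on the whole interval. The velocity of the boundary is $1+\theta\ell\,(T/t)^{\theta/4}/(4t)$, while $u_r+c\leq1+C|U|_0/t$.
As $\e^{3/4}\leq\e_0^{3/4}\ell$, the boundary remains strictly faster when $\e_0$ is small. Moreover, interpolation gives
$|U|_6\leq C\e^{9/10}(T/t)^{\theta/10}$, so \eqref{hi} implies $\|U\|_{12}\leq3\e/2$. The interval is therefore
$[T,\infty)$.

\Step{2} All the norms $\|U\|_m$ are bounded in time. Indeed, suppose that $m\geq13$ and that $\|U\|_{m-1}$ is bounded.
Then $|U|_{m-3}$ is bounded and $k<m-3$. By interpolation, $|U|_k$ decays like a power of $t$, so $\|U\|_m$ is bounded by
\eqref{hi}.

\Step{3} We now restrict to $r\geq t+a+\ell$ and allow constants to depend on the solution. Suppose that
$rU=O(t^{-\la})$ for some $\la>0$, and fix $0<\la'<\la$. By Step 2 and interpolation, all derivatives of $rU$ and $\Psi$
are $O(t^{-\la'})$. Thus, the right hand side of \eqref{Ps} is $O(t^{-1-\la''})$, where $\la''=\min(1+\la',2\la')$.
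Integrating along outgoing rays from infinity, and along incoming rays from the region $r\geq t+L$, we obtain
\begin{equation*}
(\d_t-\d_r)\Psi=O(t^{-\la''}), \qquad (\d_t+\d_r)\Psi=O(t^{-1-\la''}).
\end{equation*}
In view of \eqref{be}, this gives $rU=O(t^{-\la''})$. Starting from Step 1 and iterating, we reach any rate of decay.
\end{proof}

Next, we show that the conclusion of this proposition is impossible if the layer contains the cone $r=t+q_\infty$.

\begin{theorem}\label{lo}
Assume \eqref{L} and \eqref{qi}. Let $0<\ell\leq1$, $|a|+\ell\leq L$, $a+2\ell\leq q_\infty$ and $T\geq4L$. If $D=\{r\geq
T+a\}$ is disjoint from $K(T)$, then
\begin{equation*}
\|U(T)\|_{12,D}>\e_0\ell^2.
\end{equation*}
\end{theorem}

\begin{proof}
Suppose not, and use the coordinates $z=1/r$, $y=t-r+q_\infty$ and $\om$. By Proposition \ref{dec}, $\Psi$ and $U$ extend
by zero to smooth functions of $(z,y,\om)$ near the sphere $z=y=0$. We regard \eqref{po} as a linear equation for $\phi$
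and multiply it by $r^3$. Since
\begin{equation*}
r^3(\d_t^2-\Delta)\phi=-2\Psi_{yz}-\d_z(z^2\Psi_z)-\Delta_\om\Psi,
\end{equation*}
we obtain a linear equation for $\Psi$ whose coefficients are real and smooth across $z=0$. Up to terms that vanish to
infinite order at $z=0$, its principal symbol is
\begin{equation*}
\mathsf p=2\xi_y\xi_z+z^2\xi_z^2+|\xi_\om|^2.
\end{equation*}
By \eqref{qi}, the support of $\Psi$ lies in a wedge $\{z\geq0,\ y\geq-C_1z\}$ for some $C_1>0$. Hence, near the sphere,
$\Psi$ vanishes wherever
\begin{equation*}
h=z^2-y-2C_1z
\end{equation*}
is positive. At each point of the sphere, we compute
\begin{equation*}
\mathsf p(dh)=4C_1, \qquad H_{\mathsf p}h=-2\xi_z-4C_1\xi_y, \qquad H_{\mathsf p}^2h=8\xi_y^2.
\end{equation*}
If $\mathsf p=H_{\mathsf p}h=0$ and $\xi_y=0$, then $\xi=0$. Thus, Lemma \ref{uc} applies, and $\Psi$ vanishes in a
neighborhood of the sphere. Together with \eqref{qi} and \eqref{be}, this gives $R(t)-t<q_\infty$ for all large $t$, which
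is a contradiction.
\end{proof}

\section{Blow-up due to the Front}\label{BF}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that $T_*=\infty$. By \eqref{lip} and \eqref{son}, we have $R'=1$ on $(t_0,t_1)$. Since $R'=0$ almost everywhere
on the set where $R=R_K$, there is a time $t_2$ in this interval with $R(t_2)>R_K(t_2)$. Lemma \ref{fr} then gives
\begin{equation*}
R(t)=t+q_\infty>R_K(t), \qquad t\geq t_2.
\end{equation*}
Fix $L\geq|q_\infty|+3$ such that \eqref{L} holds, and let $T=\max(t_2,4L)$. For small $\ell$, the set $D=\{r\geq
R(T)-2\ell\}$ is disjoint from $K(T)$. Since $U(T)$ is smooth and vanishes for $r\geq R(T)$, we also have
$\|U(T)\|_{12,D}=O(\ell^3)$ as $\ell\to0$. This contradicts Theorem \ref{lo} with $a=q_\infty-2\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Fix $0<t_1<T_*$. By Theorem \ref{t1}, it suffices to rule out the inequality $R(t_1)<R+t_1$, so let us assume it. For a
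fixed unit vector $\om$, consider the half-space $B(t)=\{x\cdot\om>R-\ell+t\}$. The conservation laws give
\begin{equation}\label{hs}
\frac{d}{dt}\int_{B(t)}(\rho-1+\rho u\cdot\om)\:dx=\int_{\d B(t)}\Bigl( \rho(u\cdot\om)^2+p-1/\ga-(\rho-1) \Bigr).
\end{equation}
When $\ell$ is small, the solution is constant in $B(t_1)$. For $0\leq t\leq t_1$, the half-space lies in
\begin{equation*}
D(t)=\{r\geq R-\ell-\ell^2+(1+\ell^2/t_1)\,t\}.
\end{equation*}
The solution is smooth and is constant for $r\geq R+t$, so it differs from the constant state by $O(\ell^3)$ in $D(t)$,
along with its gradient. Thus, $D(t)$ is spacelike and the flow is isentropic there. Applying Lemma \ref{ei} to $U$ and
$\nabla U$, we get $\|U(t)\|_{H^1(D(t))}^2\leq C\mathcal E(\ell)$. The integrand on the right of \eqref{hs} is
$O(|U|^2)$, so the trace inequality on $B(t)$ bounds its integral by $C\mathcal E(\ell)$ as well. Integrating over
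$[0,t_1]$, we obtain $\mathcal M(\ell)\leq C\mathcal E(\ell)$ with $C$ independent of $\ell$, contrary to assumption.
\end{proof}

\section{Blow-up for Radial and Irrotational Data}\label{BD}

\begin{proof}[Proof of Theorem \ref{t2}]
Data with zero velocity and constant pressure are stationary. Conversely, suppose that the data are nonconstant and
$T_*=\infty$. The solution is radial by uniqueness.

\Step{1} We show that $R$ is nonincreasing. Otherwise, $R'>0$ on a set of positive measure, and $R>R_K$ almost everywhere
on that set. By Lemma \ref{cv}, $R$ has a second-order Taylor expansion at almost every such time. Fix one of these times,
say $t_0$. Then a parabola $r=f(t)$ touches $R$ from above at $t_0$, and $f'(t_0)=R'(t_0)$. If this slope were less than
$1$, Lemma \ref{sw} would show that the solution is constant near the point of contact, which is impossible. Thus,
$R'(t_0)=1$. Lemma \ref{fr} now gives \eqref{son}, contrary to Theorem \ref{t1}.

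\Step{2} At any point where $p=1/\ga$, one has $c^2=e^{S/\ga}$. Hence, $c\geq c_0$ at such points for some constant
$c_0>0$. Fix $t_c>2R(0)/c_0$ and let $\Sigma$ be the closure of the set of points $(t,r)$ with $0\leq t\leq2t_c$ at which
$(u,p)\neq(0,1/\ga)$. Consider the function
\begin{equation*}
r-R(0)\,\frac{(t-t_c)^2}{t_c^2}\:.
\end{equation*}
Suppose that it has a positive maximum on $\Sigma$. By Step 1, this is attained at a point with $0<t<2t_c$ and $r>0$. The
level curve through that point has slope less than $c_0$ in absolute value, and $(u,p)=(0,1/\ga)$ on its outer side. This
contradicts Lemma \ref{sw}.

We conclude that $(u,p)=(0,1/\ga)$ everywhere at time $t_c$. The energy \eqref{en} is then zero, so the same identity
holds at time zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose that $T_*=\infty$. Since $K$ is empty, Lemma \ref{fr} provides \eqref{qi} with $|q_\infty|\leq R(0)$.

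For part (a), we may assume \eqref{L} with $L=4$. Take $a=-3$, $\ell=1$ and $T=16$. The standard energy estimate in
$H^{12}$ gives $\|U(T)\|_{H^{12}}\leq C(\ga)\,\e_1$ when $\e_1$ is small. Since $U(T)$ is supported in the ball $r\leq17$,
the same bound holds for $\|U(T)\|_{12,D}$ with a larger constant. This contradicts Theorem \ref{lo} once $\e_1$ is small
enough.

For part (b), fix $L\geq R(0)+3$ such that \eqref{L} holds. Given a large $T$, take $\ell=1/T$ and $a=q_\infty-2\ell$. By
\eqref{qi}, the part of the disturbance that lies in $D=\{r\geq T+a\}$ is contained in a shell of thickness $C/T$.
Repeated use of Poincar\'e's inequality in the radial direction gives
\begin{equation*}
\|(\rho-1,u)(T)\|_{H^{12}(D)}\leq C_m\,T^{12-m}\,\|(\rho-1,u)(T)\|_{H^m}.
\end{equation*}
Suppose that $\|(\rho-1,u)(T)\|_{H^m}\leq\eta T^{m-26}$ for some $0<\eta\leq1$. The left hand side is then small, so it
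controls $\|U(T)\|_{H^{12}(D)}$. Each rotation costs a factor $O(T)$, whence
\begin{equation*}
\|U(T)\|_{12,D}\leq C_m\,T^{12}\cdot T^{12-m}\cdot\eta T^{m-26}=C_m\,\eta\,\ell^2.
\end{equation*}
According to Theorem \ref{lo}, this requires $\eta>\e_0/C_m$, and the proof is complete.
\end{proof}

\section{Two Uniqueness Results}\label{app}
The first lemma is a special case of H\"ormander's uniqueness theorem for strongly pseudoconvex surfaces \cite[Theorem
28.3.4]{Ho2}. For a real operator of second order and a noncharacteristic surface, the part of his condition that involves
complex covectors is vacuous.

\begin{lemma}\label{uc}
Let $\mathscr P$ be a linear operator of second order with smooth real coefficients near a point $x_0$. Denote its
principal symbol by $\mathsf p$ and the associated Hamiltonian vector field by $H_{\mathsf p}$. Let $h$ be a smooth real
function with $h(x_0)=0$ and $\mathsf p(x_0,dh)\neq0$. Suppose that $H_{\mathsf p}^2h(x_0,\xi)>0$ for each real $\xi\neq0$
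with
\begin{equation*}
\mathsf p(x_0,\xi)=H_{\mathsf p}h(x_0,\xi)=0.
\end{equation*}
Then any smooth solution of $\mathscr P\phi=0$ that vanishes in $\{h>0\}$ near $x_0$ must vanish in a neighborhood of
$x_0$.
\end{lemma}

\begin{lemma}\label{sw}
Consider a smooth radial solution of \eqref{eu}. Let $r=f(t)$ be a smooth curve through a point $(t_0,r_0)$ with
$0<t_0<T_*$, $r_0>0$ and $|f'(t_0)|<c(t_0,r_0)$. If $(u,p)=(0,1/\ga)$ for $r\geq f(t)$ near that point, then the same is
true in a full neighborhood of the point.
\end{lemma}

\begin{proof}
The functions $\pi=p-1/\ga$ and $w=u\cdot\om$ satisfy
\begin{equation*}
\d_t\pi+w\,\d_r\pi+\ga p\,(\d_rw+2w/r)=0, \qquad \d_tw+w\,\d_rw+\rho^{-1}\d_r\pi=0.
\end{equation*}
We view this as a linear homogeneous system for $(\pi,w)$ with smooth coefficients. Its characteristic speeds are $w\pm
c$, and they equal $\pm c$ at $(t_0,r_0)$. Both families of characteristics therefore cross the curve transversally.
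Diagonalizing the system and integrating along the characteristics, we obtain the result from Gronwall's inequality.
\end{proof}

\end{document}
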